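\documentclass{article}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{times}
\usepackage{fullpage}

\title{Near Optimal Entrywise $\ell_p$ Low Rank Approximation\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\T}{{\scriptscriptstyle T}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We prove that low rank approximation in the entrywise $\ell_p$ norm can be solved to within $1+\eps$ in polynomial time if the rank may grow by an amount that does not depend on the matrix.
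Let $\OPT$ be the least error of a rank $k$ approximation to $A$.
We find, deterministically, a matrix $B$ with $\|A-B\|_p\le(1+\eps)\OPT$.
Its rank is $O(k^{2/p}/\eps^2)$ for $1\le p\le 2$, which includes robust ($\ell_1$) principal component analysis, and $O(k/\eps)$ for every fixed $2\le p<\infty$.
Earlier polynomial time bicriteria algorithms lose a factor of about $k^{|1/p-1/2|}$ in the error.
For every fixed $1\le p<\infty$ we also reach $1+\eps$ with rank $k$, in randomized time $2^{\poly(k/\eps)}$ times a fixed polynomial in the input size.
\end{abstract}

\section{Introduction}
A crude solution to a fitting problem can often be made nearly optimal by enlarging it.
Boutsidis, Liberty and Sviridenko \cite{BLS} proved this for all weakly-$\alpha$-supermodular objectives: adding $\lceil\alpha k\ln(\rho/\eps)\rceil$ elements greedily turns a $\rho$-approximation into a $(1+\eps)$-approximation.
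They name matrix approximation and outlier detection among the problems of interest.
Their matrix results, however, are tied to the squared error, which is sensitive to outliers, and their $\alpha$ is a condition number of the data.
This paper shows that enlarging a solution works for matrix approximation under every $\ell_p$ error, with no assumption on the data.

\begin{definition}[$\ell_p$ Low Rank Approximation]
Let $\|M\|_p=(\sum_{ij}|M_{ij}|^p)^{1/p}$.
Given $A\in\R^{n\times d}$ and an integer $k\ge1$, find a matrix $B$ of rank at most $k$ that minimizes $\|A-B\|_p$.
We write $A^*$ for a minimizer, $E=A-A^*$ and $\OPT=\|E\|_p$.
\end{definition}

For $p=2$ the singular value decomposition (SVD) solves the problem.
The case $p=1$ is a standard formulation of robust principal component analysis and is NP-hard already for $k=1$ \cite{GV}.
For $1<p<2$, a constant factor requires time $2^{k^{\Omega(1)}}$ under the Small Set Expansion and Exponential Time Hypotheses \cite{Ban}.
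Much work therefore allows extra rank.
To our knowledge, the best polynomial time algorithms still lose a factor of about $k^{|1/p-1/2|}$, even when rank $\poly(k\log nd)$ is allowed \cite{MW,WY}.
These algorithms select columns of $A$, and this restriction has a price.
For $p=1$, selecting $\poly(k)$ columns cannot guarantee a factor $k^{1/2-\Omega(1)}$ \cite{SWZ}.

We instead extend a solution by vectors computed from its residual.
Section~\ref{sec:def} relaxes weak supermodularity to allow this, and Section~\ref{sec:greedy} shows that greedy extension still works.
In Section~\ref{sec:large} we prove that for $p\ge2$ the objective has the relaxed property with $\alpha=O(p)$ for every matrix.
For fixed $p$ this gives error $(1+\eps)\OPT$ with rank $O(k/\eps)$.

For $p<2$ the search for a greedy step is no longer a convex problem.
Section~\ref{sec:small} gets around this by letting the residual assign weights to the rows and the columns.
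Under these weights the missing correction has small nuclear norm, so a convex program finds all of it at once.
The outcome is our main result, Theorem~\ref{thm:small}: error $(1+\eps)\OPT$ with rank $O(k^{2/p}/\eps^2)$.
Finally, Section~\ref{sec:exact} uses similar weights to remove the extra rank, at the cost of a factor $2^{\poly(k/\eps)}$ in the running time.

\section{Quadratically Weakly Supermodular Set Functions}\label{sec:def}
We first fix notation.
The singular values of $M$ are $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$.
Its operator, Frobenius and nuclear norms are $\|M\|_\op$, $\|M\|_F$ and $\|M\|_*$, and $\|M\|_{(t)}=\sum_{l\le t}\sigma_l(M)$ is its Ky Fan norm.
Its rows are $M_{i\cdot}$, its columns are $M_{\cdot j}$, and $\ip MN=\sum_{ij}M_{ij}N_{ij}$.
For a matrix $X$ with rows $x_i$ put $|X|_p=(\sum_i\|x_i\|_2^p)^{1/p}$.
We assume that $0<\eps\le1$ and that $A$ has rank greater than $k$.
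Comparing $\|\cdot\|_p$ with $\|\cdot\|_F$ shows that the rank $k$ truncated SVD has error at most $\sqrt{nd}\,\OPT$.

The input is rational, and polynomial time means polynomial in its length, in $p$ and in $1/\eps$.
As usual, we describe SVDs and convex programs as if they were solved exactly.
Since $\log(1/\OPT)$ is bounded by a polynomial in the input length, polynomially many bits of accuracy suffice.

Let $f$ be a non-negative non-increasing function on the finite subsets of a ground set, which may be infinite.
In \cite{BLS}, $f$ is called weakly-$\alpha$-supermodular if the gain $f(S)-f(S\cup T)$ is at most $\alpha|T\setminus S|$ times the gain of the best single element of $T\setminus S$.
We let the element come from outside $T$, and we ask for less when $T$ gains little.

\begin{definition}
Let $\alpha\ge1$. An element $u$ is an {\it $\alpha$-step} for $S$ if for every finite set $T$
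\begin{equation}\label{eq:step}
\big(f(S)-f(S\cup T)\big)^2\le\alpha\,|T|\,\big(f(S)^2-f(S\cup\{u\})^2\big).
\end{equation}
The function $f$ is {\it quadratically weakly-$\alpha$-supermodular} if every $S$ has an $\alpha$-step.
\end{definition}

If $f^2$ is weakly-$\alpha$-supermodular on a finite ground set, then the best single element is an $\alpha$-step, because $(a-b)^2\le a^2-b^2$ for $a\ge b\ge0$.

\section{Greedy Extension Algorithm}\label{sec:greedy}
Fix a set $S^*$ of at most $k$ elements and let $f^*=f(S^*)>0$.

\begin{algorithm}[h!]
\begin{algorithmic}
\STATE {\bf input:} Quadratically weakly-$\alpha$-supermodular $f$, $S_0$, $t$
\FOR{$i=1,\dots,t$}
\STATE $S_i\gets S_{i-1}\cup\{u\}$, where $u$ is an $\alpha$-step for $S_{i-1}$
\ENDFOR
\STATE {\bf output:} $S_t$
\end{algorithmic}
\caption{Greedy extension by $\alpha$-steps}\label{alg:greedy}
\end{algorithm}

\begin{theorem}\label{thm:greedy}
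The output of Algorithm~\ref{alg:greedy} satisfies $f(S_t)\le\max\{2f^*,\,e^{-t/(8\alpha k)}f(S_0)\}$.
If $f(S_0)\le2f^*$, then $f(S_t)\le(1+4\alpha k/t)f^*$.
\end{theorem}
\begin{proof}
Write $f_i=f(S_i)$. While $f_i>f^*$, Equation~\eqref{eq:step} with $T=S^*$ gives
\[
f_i^2-f_{i+1}^2\ge (f_i-f^*)^2/(\alpha k).
\]
If $f_i\ge2f^*$ the right side is at least $f_i^2/(4\alpha k)$, which proves the first claim.
For the second, let $\delta_i=f_i/f^*-1\le1$.
Dividing by $f_i+f_{i+1}\le4f^*$ gives $\delta_{i+1}\le\delta_i-\delta_i^2/(4\alpha k)$.
Hence $1/\delta_{i+1}\ge1/\delta_i+1/(4\alpha k)$ as long as $\delta_{i+1}>0$.
\end{proof}

\section{Low Rank Approximation for $p\ge2$}\label{sec:large}
Let $2\le p<\infty$. For a finite set $S\subset\R^n$ define
\[
f(S)=\min\{\|A-L\|_p:\text{ every column of $L$ lies in }\spn S\},
\]
so that $\OPT=\min_{|S|\le k}f(S)$.
This is the multiple regression objective of \cite{BLS} in the $\ell_p$ norm, with all of $\R^n$ as the dictionary.

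Chierichetti et al.\ \cite{CGKLPW} obtain an $O(k)$-approximation with $O(k\log d)$ columns, and Woodruff and Yasuda \cite{WY} improve the factor to about $k^{1/2-1/p}$.
Greedy steps along the gradient are classical \cite{Tem,SGS}.
Bhaskara, Ruwanpathirana and Wijewardena \cite{BRW} use greedy rank one steps for this problem and obtain an additive error.
For a relative error we need a bound on the gain of a step that depends neither on $\|A\|_p$ nor on $|S|$.

We measure a correction by $\gamma(N)=\inf\{|X|_p\,|Y|_p: N=XY^\T\}$.
We use the algorithmic Grothendieck inequality of Alon and Naor \cite{AN}.
It provides an absolute constant $0<c<1$ and a deterministic polynomial time algorithm that, given $M$, finds signs $s_i,s'_j$ such that
$\sum M_{ij}s_is'_j\ge c\sum M_{ij}\ip{a_i}{b_j}$ for all unit vectors $a_i,b_j$.
Set $\alpha=4p/c^2$.

\begin{lemma}\label{lem:oracle}
Given $S$ with $f(S)>0$, one can find in polynomial time a vector $u$ with the following property.
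Whenever $A=L'+N+E'$, where the columns of $L'$ lie in $\spn S$, $\gamma(N)\le g$ and $\|E'\|_p\le e<f(S)$,
\[
f(S\cup\{u\})^2\le f(S)^2\left(1-\frac{4(f(S)-e)^2}{\alpha g^2}\right).
\]
\end{lemma}
\begin{proof}
Compute the matrix $L$ that attains $f(S)$ and let $R=A-L$.
Let $G$ be the gradient of $\|\cdot\|_p$ at $R$.
Then $\ip GR=f(S)$, and $|\ip GM|\le\|M\|_p$ for all $M$.
By the optimality of $L$, $G$ is orthogonal to every matrix with columns in $\spn S$.
Therefore $\ip GN=\ip GR-\ip G{E'}\ge f(S)-e$.

Maximize $\ip G{XY^\T}$ subject to $|X|_p\le1$ and $|Y|_p\le1$.
Since $p\ge2$, this is a convex program in the Gram matrix of the rows $x_i,y_j$, as in \cite{Nes}.
Its value is at least $(f(S)-e)/g$.
Apply the algorithm of \cite{AN} to $M_{ij}=G_{ij}\|x_i\|_2\|y_j\|_2$, and put $u_i=s_i\|x_i\|_2$ and $v_j=s'_j\|y_j\|_2$.
Then $\|uv^\T\|_p=\|u\|_p\|v\|_p\le1$ and
\[
\theta:=\ip G{uv^\T}\ge c\,(f(S)-e)/g .
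\]
The standard smoothness inequality for $p\ge2$ reads
\[
\|R-M\|_p^2\le\|R\|_p^2-2\|R\|_p\ip GM+(p-1)\|M\|_p^2 .
\]
Taking $M=(\theta f(S)/p)\,uv^\T$ gives $f(S\cup\{u\})^2\le f(S)^2(1-\theta^2/p)$.
\end{proof}

The difference between the current fit and a better one can have rank $|S|+|T|$.
The next proof removes $|S|$ by passing to a quotient space.
It adapts the argument that bounds a factorization norm by the square root of the rank; see \cite{LMSS}.

\begin{lemma}\label{lem:wsm}
The vector $u$ of Lemma~\ref{lem:oracle} is an $\alpha$-step for $S$.
In particular, $f$ is quadratically weakly-$O(p)$-supermodular for every $A$.
\end{lemma}
\begin{proof}
Let $L$ attain $f(S)$ and let $B$ attain $e=f(S\cup T)$. We may assume $e<f(S)$.
Give $\R^n/\spn S$ the norm $\|\bar z\|=\min_{s\in\spn S}\|z-s\|_p$.
The images $\bar b_j$ of the columns of $B$ span a space $W$ of dimension $r\le|T|$, and
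\[
\Big(\sum_j\|\bar b_j\|^p\Big)^{1/p}\le\|B-L\|_p\le2f(S).
\]
By John's theorem \cite{John}, $W$ has an inner product with $\ip zz\le\|z\|^2$, finitely many vectors $\bar z_l$ with $\|\bar z_l\|=1$, and numbers $c_l>0$ with $\sum c_l=r$, such that $z=\sum_lc_l\ip z{\bar z_l}\bar z_l$ for all $z\in W$.
Choose representatives $z_l\in\R^n$ with $\|z_l\|_p=1$.
Let $X$ have columns $\sqrt{c_l}\,z_l$ and let $Y_{jl}=\sqrt{c_l}\,\ip{\bar b_j}{\bar z_l}$.
Then the columns of $B-XY^\T$ lie in $\spn S$.

We have $\|y_j\|_2^2=\ip{\bar b_j}{\bar b_j}\le\|\bar b_j\|^2$, so $|Y|_p\le2f(S)$.
The triangle inequality in $\ell_{p/2}$ gives $|X|_p^2\le\sum_lc_l\|z_l\|_p^2=r$.
Lemma~\ref{lem:oracle} with $N=XY^\T$, $E'=A-B$ and $g=2f(S)\sqrt{|T|}$ is now exactly \eqref{eq:step}.
\end{proof}

Starting from the SVD, Theorem~\ref{thm:greedy} already gives rank $O(pk(\log(nd)+1/\eps))$.
To remove the logarithm we alternate extension with pruning, in the manner of forward-backward methods \cite{Zhang}.
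The pruning uses Lewis weights \cite{Lewis,CP} in the following form.
Given a matrix $L$ of rank $r$ with no zero row, one can compute in deterministic polynomial time a positive probability vector $\mu$ such that every orthonormal basis $Q$ of the column space of $\diag(\mu)^{1/2-1/p}L$ has $\|Q_{i\cdot}\|_2^2\le2r\mu_i$.

\begin{lemma}\label{lem:prune}
Let $t=\lceil8\alpha k\ln(32\sqrt\alpha)\rceil$.
Given $S$ with $|S|\le4t$, one can find in polynomial time a set $S'$ with $|S'|\le4t$ and $f(S')\le\max\{2\,\OPT,\,f(S)/2\}$.
\end{lemma}
\begin{proof}
Let $L$ attain $F=f(S)$.
In this paragraph restrict all matrices to the nonzero rows and columns of $L$.
Let $\mu$ and $\nu$ be the weights above for $L$ and $L^\T$.
Put $D=\diag(\mu)^{1/2-1/p}$ and $D'=\diag(\nu)^{1/2-1/p}$.
H\"older's inequality gives $\|D(L-A^*)D'\|_F\le\|L-A^*\|_p\le F+\OPT$.
Since $A^*$ has rank at most $k\le t$,
\[
\sigma:=\sigma_{2t+1}(DLD')\le(F+\OPT)/\sqrt t .
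\]
Split $L=L'+N$, where $DL'D'$ consists of the top $2t$ terms of the SVD of $DLD'$ and $DND'=Q\Sigma Q'^\T$ is the rest.
Then $N=XY^\T$ with $X=D^{-1}Q\Sigma$ and $Y=D'^{-1}Q'$.
Their rows satisfy $\|x_i\|_2\le\sigma\sqrt{8t}\,\mu_i^{1/p}$ and $\|y_j\|_2\le\sqrt{8t}\,\nu_j^{1/p}$.
Hence $\gamma(N)\le g:=8\sqrt t\,(F+\OPT)$.

Restart from a basis of the column space of $L'$, which has at most $2t$ elements.
Take $2t$ steps with the vectors of Lemma~\ref{lem:oracle}, stopping if the value reaches zero, and let $f_i$ be the value after $i$ steps.
Apply that lemma to $A=L'+N+(A-L)$.
While $f_i>2F$ it gives $f_{i+1}^2\le f_i^2(1-f_i^2/(\alpha g^2))$, and so $f_{i+1}^{-2}\ge f_i^{-2}+1/(\alpha g^2)$.
Therefore
\[
f_t\le\max\{2F,\,g\sqrt{\alpha/t}\}\le8\sqrt\alpha\,(F+\OPT).
\]
By Lemma~\ref{lem:wsm}, Theorem~\ref{thm:greedy} and the choice of $t$, we get $f_{2t}\le\max\{2\,\OPT,(F+\OPT)/4\}\le\max\{2\,\OPT,F/2\}$.
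\end{proof}

\begin{theorem}\label{thm:large}
For $2\le p<\infty$ there is a deterministic polynomial time algorithm that finds a matrix $B$ of rank $O(pk(\log p+1/\eps))$ with $\|A-B\|_p\le(1+\eps)\OPT$.
\end{theorem}
\begin{proof}
Start from the top $k$ left singular vectors of $A$.
After $O(\log nd)$ applications of Lemma~\ref{lem:prune} we have $f(S)\le2\,\OPT$ and $|S|=O(pk\log p)$.
Run Algorithm~\ref{alg:greedy} for $\lceil4\alpha k/\eps\rceil$ more steps.
\end{proof}

Taking $p=\Theta(\log(nd)/\eps)$ gives a $(1+\eps)$-approximation in the entrywise maximum norm as well, with rank $O(k\eps^{-2}\log(nd)\log\log(nd))$.

\section{Robust Low Rank Approximation}\label{sec:small}
Now let $1\le p\le2$.
Song, Woodruff and Zhong \cite{SWZ} gave a $\poly(k)\log d$ approximation in this range.
Mahankali and Woodruff \cite{MW} reach $k^{1/p-1/2}$ with rank $k$, both up to polylogarithmic factors.
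Nuclear norm minimization is known to recover an incoherent low rank matrix from randomly located errors \cite{CLMW}.
Weighted nuclear norms appear in \cite{SS}, and iterative reweighting as a heuristic for rank minimization in \cite{FHB}.
We show that the right row and column weights make the nuclear norm work on every input.

\begin{definition}
A {\it weighting} $w=(\mu,\nu)$ consists of positive vectors $\mu\in\R^n$ and $\nu\in\R^d$, each of sum at most $1$.
For a matrix $M$ put $M^w_{ij}=(\mu_i\nu_j)^{1/2-1/p}M_{ij}$.
\end{definition}

The third part of the next lemma is a weak form of Russo's Hausdorff--Young inequality \cite{Russo}.

\begin{lemma}\label{lem:weights}
Let $w$ and $w'$ be weightings.
\begin{enumerate}
\item $\|M\|_p\le\|M^w\|_F$.
\item If $w'\ge w/\lambda$ entrywise and $\lambda\ge1$, then $\sigma_l(M^{w'})\le\lambda\,\sigma_l(M^w)$ for all $l$.
\item If $\|M_{i\cdot}\|_p^p\le s^p\mu_i$ and $\|M_{\cdot j}\|_p^p\le s^p\nu_j$ for all $i,j$, then $\|M^w\|_{(t)}\le2s\,t^{1/p}$ for all $t\ge1$.
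\end{enumerate}
\end{lemma}
\begin{proof}
Put $m_{ij}=M_{ij}/(\mu_i\nu_j)^{1/p}$.
Then $M^w_{ij}=\sqrt{\mu_i\nu_j}\,m_{ij}$ and $\|M\|_p^p=\sum\mu_i\nu_j|m_{ij}|^p$.
Part 1 compares the $L_p$ and $L_2$ norms of $m$ under a measure of mass at most $1$.
In part 2, $M^{w'}$ is $M^w$ multiplied on each side by a diagonal matrix of norm at most $\lambda^{1/p-1/2}\le\sqrt\lambda$.

For part 3 the assumption says that $\sum_j\nu_j|m_{ij}|^p\le s^p$ for each $i$, and likewise for each $j$.
Let $b=s\,t^{1/p}$ and split $m=m'+m''$, where $m'$ keeps the entries of absolute value at most $b$.
The part of $M^w$ that comes from $m'$ has squared Frobenius norm at most $b^{2-p}s^p=s^2t^{2/p-1}$.
Its Ky Fan norm is thus at most $s\,t^{1/p}$.
For the other part, every sum $\sum_j\nu_j|m''_{ij}|$ and $\sum_i\mu_i|m''_{ij}|$ is at most $s^pb^{1-p}=s\,t^{1/p-1}$.
So for unit vectors $x$ and $y$,
\[
\sum_{ij}x_iy_j\sqrt{\mu_i\nu_j}\,m''_{ij}\le\Big(\sum_{ij}x_i^2\nu_j|m''_{ij}|\Big)^{1/2}\Big(\sum_{ij}y_j^2\mu_i|m''_{ij}|\Big)^{1/2}\le s\,t^{1/p-1}.
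\]
This bounds its operator norm, so its Ky Fan norm is also at most $s\,t^{1/p}$.
\end{proof}

Weights proportional to the row and column errors of $A^*$ would make $A^w$ close to rank $k$.
We do not know them, but a convex program finds weights with the same effect.
We may assume that $A$ has rank greater than $3k$, since otherwise $A$ itself is a valid output.

\begin{lemma}\label{lem:init}
One can find in polynomial time a weighting $w_0$ and a matrix $L$ of rank at most $3k$ such that
\[
\|(A-L)^{w_0}\|_\op\le64\,k^{1/p-1}\,\OPT .
\]
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the set of weightings with all $\mu_i\ge1/(2n)$ and all $\nu_j\ge1/(2d)$.
Let $\Lambda(w)=\prod_{l\le3k}\sigma_l(A^w)$.
In the variables $\ln\mu_i,\ln\nu_j$ the set $\mathcal W$ is convex and bounded.
We claim that $\ln\Lambda$ is convex in these variables; compare \cite{SO}.
The number $\Lambda(w)$ is the operator norm of the $3k$-th exterior power of $A^w$.
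This power has the form $e^{H}Me^{H'}$, where $M$ is fixed and the diagonal matrices $H,H'$ are linear in the variables.
For any $M$, the matrix $M^\T M$ is similar to $(e^{-H}Me^{-H'})^\T(e^{H}Me^{H'})$, so
\[
\|M\|_\op^2\le\|e^{-H}Me^{-H'}\|_\op\,\|e^{H}Me^{H'}\|_\op .
\]
This is midpoint convexity, and the claim follows by continuity.
One SVD evaluates $\Lambda$, so the ellipsoid method finds $w_0\in\mathcal W$ with $\Lambda(w_0)\le2\min_{\mathcal W}\Lambda$.

For the analysis, define $w^*\in\mathcal W$ by $\mu^*_i=\frac12(\|E_{i\cdot}\|_p^p/\OPT^p+1/n)$, and similarly for $\nu^*$.
Let $w'=(w_0+w^*)/2\in\mathcal W$.
Part 3 of Lemma~\ref{lem:weights} applies to $E$ and $w'$ with $s=4\,\OPT$.
It gives $\sigma_k(E^{w'})\le\theta:=8k^{1/p-1}\OPT$.
As $A^*$ has rank at most $k$, we get $\sigma_l(A^{w'})\le\theta$ for $l>2k$.
Using part 2 for $l\le 2k$,
\[
\prod_{l\le3k}\sigma_l(A^{w_0})\le2\Lambda(w')\le2^{2k+1}\,\theta^k\prod_{l\le2k}\sigma_l(A^{w_0}).
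\]
Hence $\sigma_{3k}(A^{w_0})\le8\theta$.
Choose $L$ so that $L^{w_0}$ is the rank $3k$ truncated SVD of $A^{w_0}$.
\end{proof}

The matrix $L$ is our crude solution, and Algorithm~\ref{alg:rew} extends it.
Write $C=A-L$.
Given a correction $N$ and a weighting $w$, let $R=C-N$ and let $N^w=U\Sigma V^\T$ be an SVD.
Define $w^R=(\mu^R,\nu^R)$ and $w^N=(\mu^N,\nu^N)$ by
\[
\mu^R_i=\frac{\|R_{i\cdot}\|_p^p}{\|R\|_p^p},\qquad
\nu^R_j=\frac{\|R_{\cdot j}\|_p^p}{\|R\|_p^p},\qquad
\mu^N_i=\frac{(U\Sigma U^\T)_{ii}}{\|N^w\|_*},\qquad
\nu^N_j=\frac{(V\Sigma V^\T)_{jj}}{\|N^w\|_*},
\]
with $0/0=0$.
Each of these four vectors is non-negative and has sum at most $1$.

\begin{algorithm}[h!]
\begin{algorithmic}
\STATE {\bf input:} $A$, the output $(w_0,L)$ of Lemma~\ref{lem:init}, a target error $\phi$, an integer $m$
\STATE $N\gets0$, \ $w\gets w_0$
\FOR{$1+\lceil\log_2n\rceil$ rounds}
\STATE $w'\gets(w_0+w+w^R+w^N)/4$
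\STATE $N'\gets\arg\min\{\|M^{w'}\|_*:\|C-M\|_p\le\phi\}$
\STATE $(N,w)\gets(N',w')$
\ENDFOR
\STATE {\bf output:} $L+N_m$, where $N_m^w$ is the rank $m$ truncated SVD of $N^w$
\end{algorithmic}
\caption{Reweighted extension}\label{alg:rew}
\end{algorithm}

The optimal correction $A^*-L$ may have a huge weighted norm, because $A^*$ may err heavily on rows or columns of small weight.
But the current solution does well on those rows and columns.
We therefore compare $N'$ with a hybrid of the two solutions.

\begin{lemma}\label{lem:round}
If $\phi\ge\OPT$, then in every round
\[
\|N'^{w'}\|_*\le\tfrac12\|N^w\|_*+k^{1/p}\big(32\,\|R\|_p+5120\,\OPT\big).
\]
\end{lemma}
\begin{proof}
Put $a_i=\|R_{i\cdot}\|_p^p+128\,\OPT^p\mu^N_i$ and $b_j=\|R_{\cdot j}\|_p^p+128\,\OPT^p\nu^N_j$.
Choose $I\subseteq[n]$ and $J\subseteq[d]$ to minimize
\[
\chi(I,J)=\sum_{i\in I,\,j\in J}|E_{ij}|^p+\sum_{i\notin I}a_i+\sum_{j\notin J}b_j .
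\]
Then $\chi(I,J)\le\chi([n],[d])=\OPT^p$.
Write $M_{IJ}$ for $M$ with all entries outside $I\times J$ set to zero, and let
\[
N_1=(A^*-L)_{IJ}=C_{IJ}-E_{IJ},\qquad N_2=N-N_{IJ}.
\]
The matrix $C-N_1-N_2$ equals $E$ on $I\times J$ and $R$ elsewhere.
So $\|C-N_1-N_2\|_p^p\le\chi(I,J)\le\phi^p$, and $N_1+N_2$ is feasible for the program that defines $N'$.
It remains to bound its weighted nuclear norm.

Removing an index $i$ from $I$ cannot decrease $\chi$. Hence for $i\in I$
\[
\sum_{j\in J}|E_{ij}|^p\le a_i\le4\big(\|R\|_p^p+128\,\OPT^p\big)\mu'_i ,
\]
and the same holds for columns.
Part 3 of Lemma~\ref{lem:weights} thus applies to $E_{IJ}$ and $w'$ with $s=4\|R\|_p+512\,\OPT$.
Since $w'\ge w_0/4$, part 2 and Lemma~\ref{lem:init} give $\|C_{IJ}^{w'}\|_\op\le256\,k^{1/p-1}\OPT$.
The rank of $N_1$ is at most $4k$, so
\[
\|N_1^{w'}\|_*=\|N_1^{w'}\|_{(4k)}\le4k\,\|C_{IJ}^{w'}\|_\op+2s(4k)^{1/p}\le k^{1/p}\big(32\,\|R\|_p+5120\,\OPT\big).
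\]

For $N_2$, let $\tau=\|N^w\|_*$, $x=\sum_{i\notin I}\mu^N_i$ and $y=\sum_{j\notin J}\nu^N_j$.
The bound $\chi(I,J)\le\OPT^p$ gives $x+y\le1/128$.
If $\Pi$ is the coordinate projection onto the rows outside $I$, then
\[
\|\Pi N^w\|_*\le\|\Pi U\Sigma^{1/2}\|_F\,\|\Sigma^{1/2}V^\T\|_F=\tau\sqrt x .
\]
In the same way, the part of $N^w$ with rows in $I$ and columns outside $J$ has nuclear norm at most $\tau\sqrt y$.
So $\|N_2^w\|_*\le\tau\sqrt{2(x+y)}\le\tau/8$.
As $w'\ge w/4$, we conclude that $\|N_2^{w'}\|_*\le\tau/2$.
\end{proof}

\begin{theorem}\label{thm:small}
For $1\le p\le2$ there is a deterministic polynomial time algorithm that finds a matrix $B$ of rank $O(k^{2/p}/\eps^2)$ with $\|A-B\|_p\le(1+\eps)\OPT$.
\end{theorem}
\begin{proof}
The SVD determines $\OPT$ to within a factor $\sqrt{nd}$.
Run Algorithm~\ref{alg:rew} for $O(\log(nd)/\eps)$ geometrically spaced values of $\phi$ and keep the best output.
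Consider a run with $\OPT\le\phi\le(1+\eps/2)\OPT$.

In the first round $\|R\|_p=\|C\|_p\le\|C^{w_0}\|_F\le64\sqrt n\,\OPT$.
In every later round $\|R\|_p\le\phi\le2\,\OPT$.
By Lemma~\ref{lem:round}, the contribution of the first round is halved $\lceil\log_2n\rceil$ times and the other contributions form a geometric series.
At the end, therefore, $\tau=\|N^w\|_*=O(k^{1/p})\,\OPT$.
Part 1 of Lemma~\ref{lem:weights} gives
\[
\|N-N_m\|_p^2\le\sum_{l>m}\sigma_l(N^w)^2\le\sigma_{m+1}(N^w)\,\tau\le\tau^2/m .
\]
For a suitable $m=O(k^{2/p}/\eps^2)$ this is at most $(\eps\,\OPT/2)^2$.
The output has rank at most $3k+m$ and error at most $\phi+\eps\,\OPT/2$.
\end{proof}

For $p=1$ the error factor drops from about $\sqrt k$ in \cite{MW} to $1+\eps$, and the rank no longer depends on the dimensions of $A$.
The rank is quadratic in $k$, whereas theirs is nearly linear.
We do not know whether rank linear in $k$ suffices for $p<2$.

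\section{Low Rank Approximation without Extra Rank}\label{sec:exact}
In this section $1\le p<\infty$ is fixed, and all implied constants and polynomials may depend on it.
Ban et al.\ \cite{Ban} give a $(1+\eps)$-approximation of rank $k$ in time $n^{\poly(k/\eps)}$ for $p<2$, and a $(3+\eps)$-approximation for $p>2$.
For $p<2$, Mahankali and Woodruff \cite{MW} reduce the time to $2^{\poly(k/\eps)}+\poly(nd)$ but return rank $3k$.
Anderson, Bakshi and Hopkins \cite{ABH} give an approximation scheme for fixed $k$ and even $p$.
We reduce the problem, for every $p$, to a dense constraint satisfaction problem and solve that by exhaustive sampling \cite{AKK}.
Dense constraint satisfaction was used for the $\ell_0$ version of the problem in \cite{CFG}.

Call a basis $U\in\R^{n\times r}$ of a subspace {\it conditioned} if $\|x\|_2\le\|Ux\|_p\le2r^2\|x\|_2$ for all $x$.
Such a basis can be computed in polynomial time by ellipsoidal rounding \cite{DDHKM}.
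Rotations preserve the property.
So every matrix of rank $r$ has a {\it conditioned factorization} $U\Sigma V^\T$, with $U,V$ conditioned and $\Sigma$ diagonal, positive and non-increasing.
By the Hahn--Banach theorem, $U$ and $V$ have left inverses $\Phi$ and $\Psi$ whose rows have norm at most $1$ in the dual of $\ell_p$.
H\"older's inequality then shows, for every $M$, that
\begin{equation}\label{eq:dual}
\text{the rows of $\Phi M$ and the columns of $M\Psi^\T$ have $\ell_p$ norm at most $\|M\|_p$, and }\ \|\Phi M\Psi^\T\|_\op\le r\|M\|_p .
\end{equation}

\begin{lemma}\label{lem:crude}
One can find in deterministic polynomial time a matrix $L$ of rank at most $k$ with $\|A-L\|_p\le\rho\,\OPT$, where $\rho=\poly(k)$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:large} or~\ref{thm:small} gives $B$ of rank $r=O(k^2)$ with $\|A-B\|_p\le2\,\OPT$.
Take a conditioned factorization $B=U\Sigma V^\T$.
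By \eqref{eq:dual}, $\|\Sigma-\Phi A^*\Psi^\T\|_\op\le3r\,\OPT$, so $\sigma_{k+1}(\Sigma)\le3r\,\OPT$.
Dropping all but the first $k$ terms changes $B$ by at most $r\cdot(2r^2)^2\cdot3r\,\OPT$.
\end{proof}

Scale $A$ so that $\|A-L\|_p=1$. Then $1/\rho\le\OPT\le1$.
The matrix $L$ can be arbitrarily large.
The next lemma describes the optimum by bounded variables in such a way that every value of the variables gives rank at most $k$.

\begin{lemma}\label{lem:chart}
One can compute in polynomial time $L_1\in\R^{n\times d}$, $\bar U\in\R^{n\times k}$, $\bar V\in\R^{d\times k}$, $K\in\R^{k\times k}$ with $\|K\|_\op\le1$, and a number $1\le\Gamma\le\poly(k)$ such that
\[
B(X,Y)=L_1+X\bar V^\T+\bar UY^\T+XKY^\T
\]
has rank at most $k$ for all $X\in\R^{n\times k}$ and $Y\in\R^{d\times k}$.
Moreover, $A^*=B(X^*,Y^*)$ for some $X^*,Y^*$, and each of $\|A-L_1\|_p$, $|\bar U|_p$, $|\bar V|_p$, $|X^*|_p$, $|Y^*|_p$ is at most $\Gamma$.
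\end{lemma}
\begin{proof}
Take a conditioned factorization $L=U\Sigma V^\T$ and let $h$ be the number of diagonal entries of $\Sigma$ that are at least $4k$.
Let $L_1=U_1\Sigma_1V_1^\T$ consist of these $h$ terms.
Pad $U_1$ and $V_1$ with zero columns to get $\bar U$ and $\bar V$, and let $K=\diag(\Sigma_1^{-1},I_{k-h})$.
Then $B(X,Y)=(\bar UK^{-1}+X)\,K\,(\bar VK^{-1}+Y)^\T$ has rank at most $k$.

Call a matrix small if its entrywise $\ell_p$ norm is at most $\poly(k)$.
The matrices $U_1$, $V_1$, $L-L_1$ and $A-L_1$ are small, and $M=A^*-L$ has $\|M\|_p\le2$.
Let $\Phi_1,\Psi_1$ be the first $h$ rows of $\Phi,\Psi$, and let $\Delta=\Phi_1M\Psi_1^\T$.
By \eqref{eq:dual}, $\|\Delta\|_\op\le2k$.
Therefore $W=\Phi_1A^*\Psi_1^\T=\Sigma_1+\Delta$ is invertible, and $\Sigma_1W^{-1}=(I+\Delta\Sigma_1^{-1})^{-1}$ has operator norm at most $2$.
So the matrices
\[
P=M\Psi_1^\T\qquad\text{and}\qquad Q^\T=\Sigma_1W^{-1}(\Phi_1M-\Delta V_1^\T)
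\]
are small.
They satisfy $A^*\Psi_1^\T=U_1\Sigma_1+P$ and $W^{-1}\Phi_1A^*=V_1^\T+\Sigma_1^{-1}Q^\T$.
Define
\[
Z=A^*-A^*\Psi_1^\T W^{-1}\Phi_1A^*=A^*-L_1-PV_1^\T-U_1Q^\T-P\Sigma_1^{-1}Q^\T .
\]
The second expression shows that $Z$ is small.
The first shows that $Z$ vanishes on the kernel of $A^*$ and on the range of $\Psi_1^\T$.
These two spaces intersect trivially because $W$ is invertible, so $Z$ has rank at most $k-h$.
A conditioned basis of its column space and \eqref{eq:dual} give $Z=P'Q'^\T$, where $P'$ and $Q'$ are small and, after padding, have $k-h$ columns.
Take $X^*=[P,P']$ and $Y^*=[Q,Q']$.
For matrices with $k$ columns, $|\cdot|_p$ and $\|\cdot\|_p$ differ by a factor of at most $\sqrt k$.
\end{proof}

\begin{theorem}\label{thm:exact}
For every fixed $1\le p<\infty$ there is a randomized algorithm that outputs a matrix $B$ of rank at most $k$ such that $\|A-B\|_p\le(1+\eps)\OPT$ with probability at least $2/3$.
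Its running time is $2^{\poly(k/\eps)}$ times a polynomial in the input length whose degree does not depend on $k$ or $\eps$.
\end{theorem}
\begin{proof}
Use Lemma~\ref{lem:chart} and let $C=A-L_1$ and $\eta=(\eps/\rho)^p/10$.
It is enough to find $X,Y$ of cost $\|A-B(X,Y)\|_p^p\le\OPT^p+10\eta$, since $10\eta\le(\eps\,\OPT)^p$.

\smallskip\noindent{\it Reweighting.}
Choose a positive probability vector $\mu$ with $\mu_i\ge(\|C_{i\cdot}\|_p^p+\|\bar U_{i\cdot}\|_2^p)/(3\Gamma^p)$.
Choose $\nu$ in the same way from the columns of $C$ and the rows of $\bar V$.
Let $u_i,x_i$ be the rows of $\bar U,X$ divided by $\mu_i^{1/p}$, let $v_j,y_j$ be the rows of $\bar V,Y$ divided by $\nu_j^{1/p}$, and let $c_{ij}=C_{ij}/(\mu_i\nu_j)^{1/p}$.
With $i\sim\mu$ and $j\sim\nu$ independent, the cost is
\[
\Ex_{i,j}\,|c_{ij}-\beta_{ij}(x_i,y_j)|^p,\qquad\text{where }\ \beta_{ij}(x,y)=\ip x{v_j}+\ip{u_i}y+x^\T Ky .
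\]
For every $i$ we have $\|u_i\|_2\le3\Gamma$ and $\Ex_j|c_{ij}|^p\le(3\Gamma)^p$.
The optimal solution has $\Ex_i\|x_i^*\|_2^p\le\Gamma^p$.
The same bounds hold for the columns.

\smallskip\noindent{\it A finite domain.}
In the optimal solution, replace by zero every $x_i^*$ and $y_j^*$ of norm greater than $b$.
By Markov's inequality the affected rows have measure at most $(\Gamma/b)^p$, and so do the affected columns.
An affected row now costs $\Ex_j|c_{ij}-\ip{u_i}{y_j}|^p\le(6\Gamma^2)^p$, and the same bound holds for an affected column.
All other entries are unchanged.
The cost thus grows by at most $2(6\Gamma^3/b)^p$, which is at most $\eta$ for some $b$ with $3\Gamma\le b\le\poly(k/\eps)$.

On the ball of radius $b$ we have $|\beta_{ij}|\le3b^2$, and moving $x$ and $y$ by at most $\zeta$ within the ball changes $\beta_{ij}$ by at most $4b\zeta$.
So, for some $\zeta=1/\poly(k/\eps)$, rounding to a $\zeta$-net $\mathcal N$ of the ball adds at most $\eta$ more.
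We obtain a solution $(x^\circ,y^\circ)$ with values in $\mathcal N$ and cost at most $\OPT^p+2\eta$, where $|\mathcal N|\le2^{\poly(k/\eps)}$.

\smallskip\noindent{\it Bounded payoffs.}
Let $H\ge3b^2$.
Put $g_{ij}(x,y)=|c_{ij}-\beta_{ij}(x,y)|^p-|c_{ij}|^p$ if $|c_{ij}|\le H$, and $g_{ij}=0$ otherwise.
Then $|g_{ij}|\le(2H)^p$ on $\mathcal N\times\mathcal N$.
When $|c_{ij}|>H$, the omitted difference has absolute value at most
\[
3b^2p\,(2|c_{ij}|)^{p-1}\le3b^2p\,2^{p-1}|c_{ij}|^p/H .
\]
Since $\Ex|c_{ij}|^p\le\Gamma^p$, some $H\le\poly(k/\eps)$ makes the cost of every solution with values in $\mathcal N$ equal to $\|C\|_p^p+\Ex\,g_{ij}(x_i,y_j)$ up to an error of $\eta$.

\smallskip\noindent{\it Sampling.}
Draw $s=\lceil2(2H)^{2p}\ln(2|\mathcal N|)/\eta^2\rceil$ independent columns $j_1,\dots,j_s$ from $\nu$.
For each $(z_1,\dots,z_s)\in\mathcal N^s$ build a solution in two stages.
First choose each $x_i\in\mathcal N$ to minimize $\sum_lg_{ij_l}(x_i,z_l)$.
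Then choose each $y_j\in\mathcal N$ to minimize $\Ex_i\,g_{ij}(x_i,y_j)$.
Output the cheapest of these $2^{\poly(k/\eps)}$ solutions.

Consider the choice $z_l=y^\circ_{j_l}$ and let
\[
\xi=\Ex_i\,\max_{x\in\mathcal N}\Big|\frac1s\sum_lg_{ij_l}(x,y^\circ_{j_l})-\Ex_j\,g_{ij}(x,y_j^\circ)\Big| .
\]
By Hoeffding's maximal inequality, the expectation of $\xi$ over the sample is at most $(2H)^p\sqrt{2\ln(2|\mathcal N|)/s}\le\eta$.
So $\xi\le3\eta$ with probability at least $2/3$.
In that case the solution built from this choice satisfies
\[
\Ex\,g_{ij}(x_i,y_j)\le\Ex\,g_{ij}(x_i,y_j^\circ)\le\Ex\,g_{ij}(x_i^\circ,y_j^\circ)+6\eta .
\]
Passing between payoffs and costs loses $2\eta$.
The cost of this solution is therefore at most $\OPT^p+10\eta$.
\end{proof}

By the lower bound of \cite{Ban} quoted in the introduction, and under the same hypotheses, the factor $2^{\poly(k)}$ cannot be replaced by $2^{k^{o(1)}}$ for $1<p<2$.
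In that range one must give up either rank, as in Theorem~\ref{thm:small}, or time, as in Theorem~\ref{thm:exact}.

\end{document}
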